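\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\nv}{\widehat{\vol}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title{Bounding Fano varieties with non-collapsed singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

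\begin{document}

\begin{abstract}
We show that klt Fano varieties of fixed dimension over algebraically closed fields form a bounded family over $\Z$, provided the local volumes of their singularities are bounded below and the multiplicities are bounded above. This holds in every dimension and every characteristic, with no assumption on the Cartier index or the anticanonical volume.

For the same singularities we prove a uniform lower bound on Seshadri constants and Matsusaka's big theorem for ample Weil divisors in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. The Borisov--Alexeev--Borisov (BAB) conjecture predicts that $\varepsilon$-klt Fano varieties of a given dimension are bounded over $\Spec\Z$. In characteristic $0$ it is a theorem of Birkar \cite{Bir21}, and the smooth case goes back to \cite{KMM92}. Birkar's proof relies on resolution of singularities, the Minimal Model Program and vanishing theorems. In characteristic $p$ the last of these fails, even on smooth Fano varieties \cite{WW26}. We study the following question:

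\begin{question}
In positive characteristic, does a uniform local condition on the singularities force Fano varieties to be bounded?
\end{question}

The known cases of the conjecture in characteristic $p$ have low dimension.
\begin{enumerate}
\item Surfaces over $k$ were treated by Alexeev \cite{Ale94}. Over imperfect fields, Bernasconi and Martin \cite{BM23} bounded geometrically integral canonical del Pezzo surfaces, and $\varepsilon$-klt ones when $p>5$. Bhutani and Das \cite{BD26} settled the remaining geometrically integral cases.
\item For threefolds, there are results for fixed Gorenstein index by Sato \cite{Sat24}. Recently J.~Liu and X.~Jiang proved the conjecture for threefolds in large characteristic, see \cite{Jia26} and the references there.
\end{enumerate}

We measure a klt singularity $x\in X$ by its multiplicity and by its local (or normalised) volume $\nv(x,X)$ in the sense of Li \cite{Li18}. Our main result answers the question in all dimensions and characteristics.

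\begin{theorem}\label{t-main}
Fix $n\geq1$ and $\varepsilon>0$. The class $\mathcal X_{n,\varepsilon}$ of $n$-dimensional klt Fano varieties $X$ over algebraically closed fields such that
\[
\nv(x,X)\geq\varepsilon\quad\text{and}\quad \mult_xX\leq 1/\varepsilon\qquad\text{for all closed points }x\in X
\]
is bounded over $\Spec\Z$.
\end{theorem}

The singularities need not be $F$-pure, Cohen--Macaulay or $\Q$-factorial, and we do not assume that they admit a resolution. Nothing is assumed about the index of $K_X$, the volume or the Picard rank. Smooth Fano varieties are the case $\varepsilon=1$ of the hypothesis. As a consequence, the irregularity is bounded on $\mathcal X_{n,\varepsilon}$ and vanishes in large characteristic (Corollary~\ref{c-irr}).

In characteristic $0$, Birkar's theorem shows that the $\varepsilon$-klt Fano varieties lie in some $\mathcal X_{n,\varepsilon'}$. We do not prove this in characteristic $p$, so Theorem~\ref{t-main} is not the full BAB conjecture. It reduces the conjecture to this inclusion.

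Two steps of the proof apply to arbitrary polarised varieties. We call a $\Q$-Cartier integral Weil divisor $L$ on $X$ a \emph{polarisation} if $L$ is ample and $L-K_X$ is nef.

\begin{theorem}\label{t-pol}
Fix $n$, $\varepsilon$ and $V$. There are $c=c(n,\varepsilon)>0$ and $m=m(n,\varepsilon,V)$ with the following property. Let $X$ be a projective klt variety of dimension $n$ over an algebraically closed field of positive characteristic, satisfying the local conditions of Theorem~\ref{t-main}, and let $L$ be a polarisation. Then
\begin{enumerate}
\item the Seshadri constant of $L$ is at least $c$ at every point of $X$;
\item if $L^n\leq V$, then $mL$ is Cartier and very ample.
\end{enumerate}
\end{theorem}

Vanishing theorems are replaced by one construction: a filtration which is compatible with the Cartier operator is dominated by a valuation of controlled log discrepancy (Proposition~\ref{p-val}). Several ingredients come from earlier work. The description of log discrepancies by the Cartier operator is the one studied by Canton \cite{Can20}. Interpolating two filtrations, and deducing a bound on covers from uniqueness of a minimiser, are ideas of Xu and Zhuang \cite{XZ21} in characteristic $0$. Proposition~\ref{p-approx} is in the spirit of \cite{ELS03}. Propagating multiplicities along chains is the method of Nadel \cite{Nad91} and Campana \cite{Cam91}, and Proposition~\ref{p-cover} is modelled on Demailly's self-intersection inequality \cite{Dem93}. Lemma~\ref{l-model} follows Musta\c t\u a and Schwede \cite{MS14}.

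The article is organised as follows. Section~\ref{s-prelim} fixes notation and lists the results we quote. In Section~\ref{s-val} we construct valuations from filtrations. In Section~\ref{s-local} we bound denominators and torsion of local divisor classes. Section~\ref{s-sesh} contains the bounds on Seshadri constants and on the anticanonical volume. In Section~\ref{s-bdd} we prove Theorems~\ref{t-main} and~\ref{t-pol}.

\section{Preliminaries}\label{s-prelim}

\subsection{Notations}
\begin{enumerate}
\item Unless otherwise stated, $X$ is a normal $\Q$-Gorenstein variety of dimension $n$ over $k$, and $q=p^e$. Points are closed, subvarieties are integral, and $0<\varepsilon\leq1$.
\item Valuations are real valuations of $k(X)$, trivial on $k$. A valuation is \emph{divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal model. Centres are regarded as closed subsets. We say $X$ is klt if all divisorial valuations centred on $X$ have positive log discrepancy.
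\item For $x\in X$ we write $(R,\fm)$ for the local ring and $R(D)$ for the stalk of $\cO_X(D)$. We put $\fa_\lambda(v)=\{f\in R\mid v(f)\geq\lambda\}$. For $v$ divisorial with centre $x$, $\vol(v)=\lim n!\dim(R/\fa_\lambda(v))/\lambda^n$; the limit exists by \cite{Cut13}. The local volume $\nv(x,X)$ is the infimum of $A(v)^n\vol(v)$ over these $v$, where $A$ is the log discrepancy.
\item For $f\in R$ we put $\ord_xf=\lim_j\frac1j\max\{i\mid f^j\in\fm^i\}$. This is the minimum of $v(f)/v(\fm)$ over the Rees valuations of $\fm$. It extends to effective $\Q$-Cartier $\Q$-divisors by homogeneity.
\item For an ample $\Q$-divisor $H$, we denote by $|H|_\Q$ the set of effective $\Q$-divisors $\Q$-linearly equivalent to $H$, and by $s(H;x)$ the Seshadri constant.
\item A class of projective varieties is \emph{bounded over $\Spec\Z$} if its members are base changes of fibres of one flat projective morphism of schemes of finite type over $\Z$. Geometrically integral subvarieties of $\mathbb P^N$ of bounded degree are bounded \cite[Corollaire 6.11]{Kle71}.
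\end{enumerate}

\subsection{Quoted results}
We use two theorems of Rees.

\begin{theorem}[\cite{Ree61, Ree89}]\label{t-rees}
Let $x\in X$.
\begin{enumerate}
\item For an ideal $\fa\subset R$ there are $g_1,\dots,g_n\in\fa$ and $N$ with $\overline{\fa^j}\subset(g_1,\dots,g_n)^{j-N}$ for all $j\geq N$.
\item If $v,w$ are divisorial, $v$ has centre $x$ and $w\geq0$ on $R$, then $w\leq Cv$ on $R$ for some $C$.
\end{enumerate}
\end{theorem}

Part (2) is Izumi's theorem when $w$ has centre $x$. The general case follows by bounding $\ord_E(f)$ by the multiplicity of $\dv f$ at a point of $E$ over $x$, which is a positive combination of the Rees valuations of that point.

\begin{theorem}\label{t-quoted}
Consider schemes of finite type over $k$.
\begin{enumerate}
\item \cite[Theorem 1.9, Lemma 1.4]{Kee99} A nef line bundle on a projective scheme is semiample if it is so on the closure of the union of the subvarieties on which it is not big. Semiampleness can be checked after a finite universal homeomorphism.
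\item \cite[Theorem 6, Corollary 48]{Kol12} A finite set-theoretic equivalence relation on a projective scheme has a geometric quotient, which is a proper scheme.
\item \cite[Theorem 1.1]{CT20} A line bundle which is semiample on the fibre over every scheme-theoretic point of a projective morphism is relatively semiample.
\item \cite[Theorem 7.3]{dJ96} A projective variety has a generically purely inseparable projective alteration which is the quotient of a smooth variety by a finite group. Such a quotient is normal and $\Q$-factorial.
\item \cite{Tak07} The volume of a big line bundle $B$ on a projective variety of dimension $n$ is the limit of $j^{-n}$ times the moving self-intersection number of $|jB|$.
\end{enumerate}
\end{theorem}

\subsection{Log discrepancies and the Cartier operator}
Let $\eta\neq0$ be a rational $n$-form, $K_X=\dv\eta$, and let $C$ be the Cartier operator. Put $\phi(f)=C(f\eta)/\eta$. The map $\phi$ is additive and satisfies $\phi(g^pf)=g\phi(f)$. It sends $\cO_X(K_X+pD)$ into $\cO_X(K_X+D)$ for every Weil divisor $D$. Every $k(X)^p$-linear form on $k(X)$ is $f\mapsto\phi(gf)^p$ for some $g$.

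\begin{definition}[cf.\ \cite{Can20}]
For a valuation $v$ centred on $X$ we set
\[
v(\eta)=\sup_{\phi(f)\neq0}\frac{v(f)-p\,v(\phi(f))}{p-1}\in\mathbb R\cup\{\infty\},\qquad A(v)=v(\eta)-v(K_X).
\]
\end{definition}

One checks $v(g\eta)=v(g)+v(\eta)$, so $A(v)$ does not depend on $\eta$. If it is finite, then
\begin{equation}\label{e-cartier}
v(\phi^e(f))+v(\eta)\geq\bigl(v(f)+v(\eta)\bigr)/q\qquad\text{for all }f\text{ and }e.
\end{equation}

Let $v=\ord_E$. Choose a uniformiser $x_1$ and lifts $x_2,\dots,x_n$ of a separating transcendence basis of $k(E)$. The form $\eta_0=\bigwedge dx_i/x_i$ is fixed by $C$. Its operator $\phi$ sends $\sum_{0\leq\alpha_i<p}f_\alpha^px^\alpha$ to $f_0$, and $v$ of such a sum is the minimum of $v$ on its terms. So $v(\eta_0)=0$, and $A(v)$ is the usual log discrepancy.

It is convenient to recast the hypothesis of Theorem~\ref{t-main} as follows.

\begin{definition}
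We say $X$ is \emph{$\varepsilon$-Skoda} if
\begin{equation}\label{e-skoda}
\varepsilon\,v(f)\leq A(v)\ord_xf
\end{equation}
for all $x\in X$, all $0\neq f\in\fm$ and all divisorial $v$ whose centre contains $x$.
\end{definition}

For smooth $X$ and $\varepsilon=1$ this is Skoda's inequality between log canonical thresholds and multiplicities. Proposition~\ref{p-equiv} shows that the two hypotheses are equivalent up to changing $\varepsilon$.

\section{Valuations and filtrations}\label{s-val}

In this section we show that every valuation of finite log discrepancy is close to a divisorial one, and we construct such valuations from filtrations.

\subsection{Approximation by divisorial valuations}
Fix $x\in X$ and choose $\eta$ with $K_X\geq0$ near $x$. Then $\phi^e(R)\subset R(K_X)$ for all $e$.

\begin{lemma}\label{l-rees}
Let $w$ be a Rees valuation of an ideal $\fa\subset R$. There is $N$ such that, for all large $q$, some $g\in\phi^e(\fa^{(n+1)q-N})$ satisfies $w(g)\leq(n+1)w(\fa)-w(\eta)$. In particular $A(w)\leq(n+1)w(\fa)$.
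\end{lemma}

\begin{proof}
Write $\eta_0=c\eta$ with $\eta_0$ as above, so that $\phi(c)=c$ and $w(c)=-w(\eta)$. Let $Y$ be the normalised blow-up of $\fa$ and $P\subset Y$ the divisor of $w$. The sheaf $\fa\cO_Y$ is ample. So for some $t>n$ there is a section $z$ of $\fa^t\cO_Y$ which does not vanish along $P$, but vanishes along all other poles of $c$. For large $q$, the function $cz^q$ lies in $\overline{\fa^{tq-N'}}$ with $N'$ independent of $q$. By Theorem~\ref{t-rees}(1) and the pigeonhole principle,
\[
cz^q\in(g_1,\dots,g_n)^{tq-N}\subset(g_1^q,\dots,g_n^q)^{t-n-1}\,\fa^{(n+1)q-N}.
\]
Applying $\phi^e$ gives $cz\in\fa^{t-n-1}\phi^e(\fa^{(n+1)q-N})$. Since $w(cz)=tw(\fa)-w(\eta)$, we find $g$. The last claim follows from $w(g)\geq-w(K_X)$.
\end{proof}

\begin{proposition}\label{p-approx}
Let $u$ be a non-trivial valuation with $u\geq0$ on $R$ and $A(u)<\infty$. For every $\delta>0$ there is a divisorial valuation $w$ with $w\geq u$ on $R$ and $A(w)\leq A(u)+\delta$. In particular, if $X$ is $\varepsilon$-Skoda, then \eqref{e-skoda} holds for all valuations whose centre contains $x$.
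\end{proposition}

\begin{proof}
Put $a=u(\eta)$ and choose $0\neq b\in R$ with $bR(K_X)\subset R$. Fix $\delta>0$.

\emph{Step 1: an almost orthogonal basis.} Let $f_0$ almost attain the supremum defining $a$. For $y\neq0$, the $k(X)^p$-linear projection
\[
f\mapsto y\,\bigl(\phi(ff_0/y)/\phi(f_0)\bigr)^p
\]
onto the line spanned by $y$ lowers $u$ by an arbitrarily small amount. Passing to its kernel and repeating, we find $y_i,y_i^*$ for $1\leq i\leq p^n$ such that $f=\sum y_i\phi(y_i^*f)^p$ for all $f$, with every summand of value at least $u(f)-\delta$. By the definition of $a$,
\[
u(y_iy_i^*)\geq(p-1)a-\delta.
\]
After rescaling by $p$-th powers we may assume $y_i^*\in R$. For $I=(i_0,\dots,i_{e-1})$ put $y_I=\prod y_{i_j}^{p^j}$ and define $y_I^*$ likewise. Iteration gives
\begin{equation}\label{e-expand}
f=\sum_Iy_I\,\phi^e(y_I^*f)^q.
\end{equation}

\emph{Step 2: the choice of $w$.} The numbers $c_I=u(y_I^*)/q-(1-1/q)a+u(b)$ are bounded independently of $e$ and $I$. Let $\Gamma$ be the value group. If $\Gamma$ is discrete, the semigroup $u(R\setminus0)$ contains all its large elements. Otherwise this semigroup meets every interval of length $\delta$ which lies far enough to the right. Hence there are $M>0$ and a finite set $Z\subset R$ such that, for each $I$, some $z_I\in Z$ satisfies
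\[
\sup\bigl(\Gamma\cap(-\infty,M-c_I]\bigr)\leq u(z_I)\leq M-c_I+\delta.
\]

Let $h\in R$ be the product of $b$, the elements of $Z$, and numerators and denominators of the $y_i$. Let $\mu\in\Gamma$ be large and $\fa=\fa_\mu(u)$. Normalise the Rees valuations of $\fa$ by $w(\fa)=\mu$. One of them satisfies $w(h)\leq u(h)$, since otherwise $h^i\in\overline{\fa^j}$ for some $i,j$ with $j\mu>iu(h)$. Fix this $w$.

For fixed $f\in R$ with $u(f)>0$ we have $w(f)\geq\mu/\lceil\mu/u(f)\rceil$, which tends to $u(f)$ as $\mu\to\infty$. Applying this to the factors of $h$, we see that $|w-u|\leq\delta$ on $b$, on $Z$ and on the $y_i$ once $\mu$ is large.

\emph{Step 3: comparison of $w$ and $u$.} Put $\lambda=\mu-M$ and let $f\in\fa_{q\lambda}(u)$. By \eqref{e-cartier}, the element $g_I=b\,\phi^e(y_I^*f)$ of $R$ has $u(g_I)\geq\lambda+c_I$. Thus $g_Iz_I\in\fa$, and $w(g_I)\geq\lambda+c_I-2\delta$. Now \eqref{e-expand} gives
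\[
w(f)\geq\min_I\bigl(q\lambda+w(y_I)+u(y_I^*)-(q-1)a-3q\delta\bigr)\geq q(\lambda-5\delta).
\]
Applying this to powers of a given element, we get $w\geq(1-5\delta/\lambda)u$ on $R$.

\emph{Step 4: the log discrepancy.} Take $g$ as in Lemma~\ref{l-rees}. For large $q$, \eqref{e-cartier} gives $u(g)\geq(n+1)\mu-a-\delta$. Step 3 applied to $bg$ yields
\[
(n+1)\mu-w(\eta)+w(b)\geq(1-5\delta/\lambda)\bigl((n+1)\mu-a-\delta+u(b)\bigr).
\]
So $w(\eta)\leq a+(5n+12)\delta$ for large $\mu$. The valuation $w/(1-5\delta/\lambda)$ dominates $u$ on $R$, hence also on $K_X$. As $\delta$ is arbitrary, we conclude.
\end{proof}

\subsection{Admissible filtrations}
Let $U$ be either a projective $X$ or $\Spec R$. Let $m\mapsto D_m$ be a homomorphism from a lattice $M$ to the $\Q$-Cartier Weil divisors on $U$, with $D_\kappa=K_X$ for some $\kappa\in M$. In the projective case we assume that some $D_m$ is ample. Put
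\[
S=\bigoplus_{m\in M}S_m,\qquad S_m=H^0(U,\cO(D_m)).
\]
We only consider homogeneous elements, and we write $D_s=\dv s+D_m$ for $s\in S_m$. We regard $\phi$ as a map $S_{\kappa+pm}\to S_{\kappa+m}$.

\begin{definition}
A \emph{filtration} is a function $F$ on homogeneous elements, with values in $[0,\infty]$, such that $F(0)=\infty$, $F(s+s')\geq\min\{F(s),F(s')\}$ and $F(ss')\geq F(s)+F(s')$. We write $F^\lambda=\{F\geq\lambda\}$. We say $F$ is \emph{finite} if $\bar F(s)=\lim F(s^j)/j$ is finite for all $s\neq0$. We say $F$ is \emph{$a$-admissible} if
\[
F(\phi(s))+a\geq(F(s)+a)/p\qquad\text{for all }m\text{ and }s\in S_{\kappa+pm}.
\]
\end{definition}

By \eqref{e-cartier}, a valuation $v$ defines an $A(v)$-admissible filtration $s\mapsto v(D_s)$. Given two filtrations, set
\[
(F\boxplus F')(s)=\sup\Bigl\{\min_i\bigl(F(s_i)+F'(s_i)\bigr)\Bigm| s=\textstyle\sum_i s_i\Bigr\}.
\]
This is a filtration. As $\phi$ is additive, it is $(a+a')$-admissible if $F$ is $a$-admissible and $F'$ is $a'$-admissible.

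\begin{proposition}\label{p-val}
Let $F$ be finite and $a$-admissible. Let $g\neq0$ be such that $U\setminus\Supp D_g$ is regular, with $D_g$ ample in the projective case and $g\in R$ in the local case. Then there are a valuation $w$ centred on $U$ and a homomorphism $\chi\colon M\to\mathbb R$ such that
\[
w(D_s)+\chi(\deg s)\geq F(s)\ \text{ for all }s,\qquad w(D_g)+\chi(\deg g)=\bar F(g),\qquad A(w)\leq a+\chi(\kappa).
\]
In the local case $\chi=0$.
\end{proposition}

\begin{proof}
Choose $c_0\neq0$ with $\phi(c_0)=c_0$, and $h\in S$ such that $c=c_0h$ lies in $S_{\kappa+\deg h}$. Then $cs=\phi^e(c_0h^qs^q)$ for all $e$, so $F(cs)+a\geq\bar F(s)$. Therefore the filtration $G=\bar F$ satisfies $G(1)=0$, $G(s^j)=jG(s)$ and
\begin{equation}\label{e-weak}
G(\phi^e(cs))+a\geq G(s)/q\qquad\text{whenever }\deg(cs)\in\kappa+qM.
\end{equation}

We use the smoothing procedure of \cite[1.3.2]{BGR84}. For any filtration $G$ with these three properties and any $y$ with $G(y)<\infty$, the non-decreasing limit
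\[
G_y(s)=\lim_{j\to\infty}\bigl(G(y^js)-jG(y)\bigr)
\]
is a filtration $G_y\geq G$ with the same properties. For \eqref{e-weak}, use $y^j\phi^e(cs)=\phi^e(cy^{qj}s)$. The element $y$ is multiplicative for $G_y$, in the sense that $G_y(ys)=G_y(y)+G_y(s)$ for all $s$, and $G_y(y)=G(y)$. Elements which are multiplicative for $G$ remain so, with the same value.

Start from $\bar F_g$. By Zorn's lemma there is a maximal filtration $u\geq\bar F_g$ with the three properties for which $g$ is multiplicative of value $\bar F(g)$. By maximality, every element of finite value is multiplicative.

Suppose $u(s_0)=\infty$ with $s_0\neq0$. On the regular affine scheme $U\setminus\Supp D_g$, the map $\phi^e\colon\cO((1-q)K_X-D_{cs_0})\to\cO$ is surjective for large $e$. Clearing denominators, we get $g^j=\phi^e(cs_0s)$ for some $j$ and $s$. This contradicts \eqref{e-weak}. So $u$ is finite on non-zero elements.

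Hence $w(s/s')=u(s)-u(s')$, for $s,s'$ of equal degree, is a valuation centred on $U$, and $u(s)=w(D_s)+\chi(\deg s)$ for a homomorphism $\chi$. In the local case, apply $u\geq0$ to generators of $R(\pm D_m)$ with $D_m$ Cartier to get $\chi=0$.

It remains to show $w(\eta)\leq a'$, where $a'=a+\chi(\kappa)+w(K_X)$. Any $f\in k(X)$ can be written as $cs/s'^q$ with $\deg(cs)=\kappa+q\deg s'$. So \eqref{e-weak} gives
\[
w(\phi^e(f))+a'\geq(w(f)-b)/q
\]
with $b$ independent of $f$ and $e$. Given $f$ with $f'=\phi(f)\neq0$, put $f_1=f$ and $f_{e+1}=f\,(f_e/f')^p$. Then
\[
\phi^e(f_e)=f',\qquad w(f_e)-qw(f')=\tfrac{q-1}{p-1}\bigl(w(f)-pw(f')\bigr).
\]
Applying the inequality to $f_e$ and letting $e\to\infty$ gives $w(f)-pw(f')\leq(p-1)a'$.
\end{proof}

\begin{corollary}\label{c-convex}
Let $X$ be projective and $\varepsilon$-Skoda. Let $H$ be an ample $\Q$-divisor and $\tau\in\{1,-1\}$, with $\tau H-K_X$ nef. Let $v,v'$ be valuations of finite log discrepancy, and let
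\[
t_0>\lim_{\delta\to0^+}\sup\{v'(D)\mid D\in|H|_\Q,\ v(D)\leq\delta\}.
\]
Then there are a valuation $w$ and $t\in[0,t_0]$ such that
\[
A(w)\leq A(v)+A(v')+\tau t,\qquad w(D)\geq v(D)+v'(D)-t\ \text{ for all }D\in|H|_\Q.
\]
\end{corollary}

\begin{proof}
Let $M=\Z^2$ have as basis $\kappa$ and a Cartier multiple of $H$, and put $F=v\boxplus v'$. By Proposition~\ref{p-approx}, $v(D)$ and $v'(D)$ are at most a constant times $D\cdot H^{n-1}$. So $F$ is finite.

Take $g=g_1^jg_2$, where $g_1,g_2$ are sections of multiples of $H$, $v(D_{g_1})=0$, and $g_2$ vanishes on the singular locus. Write $D_g\sim_\Q dH$. Given $\delta>0$, we have $v(D_g)\leq\delta d$ for large $j$. In any decomposition $g^i=\sum s_l$, some summand has $v(D_{s_l})\leq\delta di$. Hence $\bar F(g)\leq t_0d$ if $\delta$ is small.

Apply Proposition~\ref{p-val} and put $t=\chi(H)$. Then $t\leq t_0$, and the inequality for $w(D)$ holds. A multiple of an ample divisor has a section which does not vanish on the centre of $w$, so $\chi\geq0$ on ample degrees. This gives $t\geq0$ and $\chi(\kappa)\leq\tau t$.
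\end{proof}

\section{Bounds on multiplicities and local torsion}\label{s-local}

In this section we study a point $x\in X$. We degenerate the order of vanishing at smooth points to a filtration at $x$, and compare its colength with \eqref{e-skoda}.

\begin{lemma}\label{l-limit}
Let $D$ be a Weil divisor with $r_0D$ Cartier at $x$. Let $C$ be a curve through $x$ which meets $X_{\mathrm{reg}}\setminus\Supp D$, and let $\gamma$ be a point of its normalisation over $x$. Suppose $\ord_\gamma(D)\equiv-1/r\pmod\Z$. Then $\bigoplus_{i,j}R(iK_X+jD)$ carries a finite $n$-admissible integer-valued filtration $F$ with
\begin{equation}\label{e-colength}
\sum_{j=0}^{r_0-1}\dim R(iK_X+jD)/F^\lambda=\frac{r_0}{r}\binom{\lambda+n-1}{n}
\end{equation}
for all $i$ and all integers $\lambda\geq0$.
\end{lemma}

\begin{proof}
Choose $\eta$ with $C\not\subset\Supp K_X$. Choose $\zeta\in k(C)$ such that $\dv\zeta-D$ has order $1/r$ at $\gamma$ and negative order at the other points over $x$. Let $\Gamma\subset X\times\mathbb G_m$ be the graph of $\zeta$, and let $z$ be the coordinate on $\mathbb G_m$. The generic point of $\Gamma$ is a smooth point of codimension $n$. For $s\in R(iK_X+jD)$ put
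\[
F(s)=\sup\Bigl\{\ord_\Gamma\Bigl(sz^j+\sum_{l>j}s_lz^l\Bigr)\Bigm| s_l\in R(iK_X+lD),\text{ almost all zero}\Bigr\}.
\]
Lowest terms multiply, so $F$ is a filtration. The operator attached to $\eta\wedge dz/z$ sends $\sum s_lz^l$ to $\sum\phi(s_{pl})z^l$, and $\ord_\Gamma$ has log discrepancy $n$. So $F$ is $n$-admissible by \eqref{e-cartier}.

Let $h$ generate $R(r_0D)$ and put $\theta=hz^{r_0}$. Let $Q$ be the quotient of $\bigoplus_{j\geq0}R(iK_X+jD)z^j$ by the elements with $\ord_\Gamma\geq\lambda$. Filtering by the lowest degree shows that the left side of \eqref{e-colength} is $\dim Q/\theta Q$.

The module $Q$ is finite over $R[\theta]$. Its only associated prime is $\mathfrak p=\ker(R[\theta]\to k(\Gamma))$, and its length there is $\binom{\lambda+n-1}{n}$. On $\Gamma$, the function $\theta$ has order $r_0/r$ at $\gamma$ and poles at the other points over $x$. Thus the normalisation of $R[\theta]/\mathfrak p$ is the local ring of $\gamma$, and \eqref{e-colength} follows from \cite[Lemma A.2.7, Example 1.2.3]{Ful98}.

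By \eqref{e-colength}, $F^1\supset\fm^\nu$ for some $\nu$. If $F$ is not finite, then $\bar F(f)=\infty$ for some $0\neq f\in R$. For every $b$ there is then a $j$ with $F^{bj}\supset(f^j,\fm^{\nu bj})$. This bounds \eqref{e-colength} at $\lambda=bj$ by $j(bj)^{n-1}$ times a constant independent of $b$ and $j$, which is absurd for large $b$.
\end{proof}

From now on we put $N=\lfloor(n/\varepsilon)^n\rfloor$.

\begin{theorem}\label{t-local}
Let $X$ be $\varepsilon$-Skoda and $x\in X$.
\begin{enumerate}
\item We have $\mult_xX\leq N$. There is a valuation $v_x$ with $A(v_x)\leq n$ and $\ord_x\leq v_x\leq(n/\varepsilon)\ord_x$ on $R$.
\item Let $D$ be a $\Q$-Cartier Weil divisor. Its order along any branch at $x$ of a curve meeting $X_{\mathrm{reg}}\setminus\Supp D$ has denominator at most $N$.
\item For a prime $\ell>N$ different from $p$, the class group of the henselisation $R^h$ has no $\ell$-torsion.
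\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be a finite $n$-admissible filtration on $\bigoplus R(iK_X+jD)$ whose steps have finite colength in each summand. We claim that each summand $R(D')$ satisfies
\begin{equation}\label{e-lower}
\dim R(D')/F^\lambda\geq(1-o(1))\,\mult_xX\cdot\frac{(\varepsilon\lambda/n)^n}{n!}\qquad(\lambda\to\infty).
\end{equation}
Proposition~\ref{p-val} gives $w\geq F$ with $A(w)\leq n$. Its centre is $x$, because $F^1$ contains a power of $\fm$. Fix $0\neq h\in R(-D')$. By Proposition~\ref{p-approx} and Theorem~\ref{t-rees}(1), multiplication by $h$ maps $F^\lambda$ into $\fm^{\varepsilon\lambda/n-O(1)}$. Since $R/hR(D')$ has dimension less than $n$, the claim follows.

The claim also holds on an \'etale neighbourhood of $x$. Indeed, the restriction of $w$ to $k(X)$ has log discrepancy at most $n$, and \eqref{e-skoda} for $w$ extends from $R$ by $\fm$-adic approximation.

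For (2), let $r$ be the denominator. After replacing $D$ by a multiple, Lemma~\ref{l-limit} applies. Comparing \eqref{e-colength} and \eqref{e-lower} gives $r\mult_xX\leq(n/\varepsilon)^n$. For (1), take $D=0$ and $r=r_0=1$. Then $F^1\cap R=\fm$, and we let $v_x$ be the valuation $w$ above.

For (3), pass to an \'etale neighbourhood and suppose that $D$ has order $\ell\neq p$ at $x$. The cyclic cover $\tilde R=\bigoplus_{j=0}^{\ell-1}R(jD)$ is a normal local ring, \'etale over $R$ in codimension one, with an action of $\mu_\ell$. Let $r_1$ be the index of $K_X$. For a filtration $F$ on $\bigoplus_i\tilde R(iK_X)$ and $\beta>0$, set
\[
\mathcal E_\beta(F)=\sum_{i=0}^{r_1-1}\beta\int_0^\infty e^{-\beta\lambda}\dim\bigl(\tilde R(iK_X)/F^\lambda\bigr)\,d\lambda.
\]
This is the sum of $e^{-\beta\lambda}$ over the jumping numbers $\lambda$, counted with multiplicity.

Lemma~\ref{l-limit} on $\tilde R$, with the zero divisor, gives $F_0$ with $\mathcal E_\beta(F_0)=r_1(1-e^{-\beta})^{-n}$. By Propositions~\ref{p-val} and~\ref{p-approx} and Theorem~\ref{t-rees}(2), there is a divisorial valuation $w_0$ all of whose conjugates dominate $F_0$. Let $\mathcal C$ be the set of $n$-admissible filtrations which are dominated by all conjugates of $w_0$ and satisfy $\mathcal E_\beta(F)\leq\mathcal E_\beta(F_0)$ for all $\beta$. It is stable under $\mu_\ell$.

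For $F,F'\in\mathcal C$ let $F''=\frac12(F\boxplus F')$. We claim
\begin{equation}\label{e-mid}
2\mathcal E_\beta(F'')\leq\mathcal E_\beta(F)+\mathcal E_\beta(F')-\sup_s\bigl(e^{-\beta F(s)/2}-e^{-\beta F'(s)/2}\bigr)^2.
\end{equation}
Filtrations are invariant under multiplication by homogeneous units, so it suffices to consider degrees $0\leq i<r_1$. Truncate $F$ and $F'$ at a level $T$ and divide by $F^T\cap F'^T$. The quotient has dimension $O(e^{\beta T/2})$, since $\mathcal E_{\beta/2}$ is finite.

Choose a homogeneous basis of the quotient compatible with both filtrations, with values $a_j,a'_j\leq T$. On its elements $F''\geq(a_j+a'_j)/2$, and
\[
2e^{-\beta(a_j+a'_j)/2}=e^{-\beta a_j}+e^{-\beta a'_j}-\bigl(e^{-\beta a_j/2}-e^{-\beta a'_j/2}\bigr)^2.
\]
The truncated values of any $s$ are the minima of the $a_j$ and of the $a_j'$ over its support in this basis. Summing over $j$ and letting $T\to\infty$ proves \eqref{e-mid}. In particular $F''\in\mathcal C$.

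Let $F_j\in\mathcal C$ be a minimising sequence for $\mathcal E_1$. By \eqref{e-mid}, the functions $e^{-F_j/2}$ converge uniformly, and the limit does not depend on the sequence. The limit filtration $F$ lies in $\mathcal C$ by Fatou's lemma, and it is $\mu_\ell$-invariant. So each $F^\lambda$ is the sum of its intersections with the $R(iK_X+jD)$, and $F$ restricts to a finite $n$-admissible filtration on these modules. By \eqref{e-lower},
\[
r_1(1-e^{-\beta})^{-n}\geq\mathcal E_\beta(F)\geq(1-o(1))\,r_1\ell\,(\varepsilon/n)^n\beta^{-n}\qquad(\beta\to0).
\]
Hence $\ell\leq N$.
\end{proof}

Theorem~\ref{t-local} does not yet bound Cartier indices, but it does bound the denominators of intersection numbers.

\begin{corollary}\label{c-integral}
Let $X$ be projective and $\varepsilon$-Skoda, let $L$ be a $\Q$-Cartier Weil divisor, and put $r=N!$. The pull-back of $rL$ to any normal birational model is integral. Moreover, $r^{2d}L^d\cdot Z\in\Z$ for every subvariety $Z$ of dimension $d$.
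\end{corollary}

\begin{proof}
The coefficient of a prime divisor on a normal model is the order along a general transversal curve. So the first claim follows from Theorem~\ref{t-local}(2).

For the second, by induction on $d$ it suffices to represent $r^2L\cdot Z$ by an integral cycle. We may assume $Z\neq X$. Let $g\colon X'\to X$ be the normalised blow-up of $Z$. Over the generic point of $Z$, the exceptional divisor has degree $\mult_ZX\leq N$. Cutting one of its components by general hyperplanes, we find a subvariety $Z'\subset X'$ which meets $X'_{\mathrm{reg}}$ and has degree at most $N$ over $Z$. Choose a Weil divisor $D'\sim g^*(rL)$ whose support does not contain $Z'$.

Consider a branch of a curve meeting $X'_{\mathrm{reg}}\setminus\Supp D'$. It is a smooth point of $X'$ over the henselian field of algebraic Laurent series. By the implicit function theorem, we can move this point into any dense open subset without changing its centre or the order of $D'$. So this order is an integer by Theorem~\ref{t-local}(2). Applying this to transversal curves on the normalisation of $Z'$ shows that $D'\cdot Z'$ is integral. Its push-forward represents $\deg(Z'/Z)\,rL\cdot Z$.
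\end{proof}

\begin{proposition}\label{p-equiv}
If $X$ is $\varepsilon$-Skoda, then $X$ is klt, $\nv(x,X)\geq\varepsilon^n$ and $\mult_xX\leq N$ for all $x$. Conversely, if $X$ is klt with $\nv(x,X)\geq\varepsilon$ and $\mult_xX\leq1/\varepsilon$ for all $x$, then $X$ is $\varepsilon'$-Skoda for $\varepsilon'=\varepsilon^2/(n(n+3)^n)$.
\end{proposition}

\begin{proof}
The first statement follows from \eqref{e-skoda} and Theorem~\ref{t-local}(1).

For the converse, let $w$ be divisorial with $w\geq0$ on $R$ and $A(w)=1$, and let $0\neq f\in\fm$ with $w(f)>0$. Choose a Rees valuation $v$ of $\fm$ with $v(\fm)=1$ and $v(f)=\ord_xf$. Then $\vol(v)\leq1/\varepsilon$, and $A(v)\leq n+1$ by Lemma~\ref{l-rees}.

The filtration $v\boxplus w$ on $\bigoplus R(iK_X)$ is finite by Theorem~\ref{t-rees}(2). Propositions~\ref{p-val} and~\ref{p-approx} give a divisorial $u\geq v+w$ with $A(u)\leq n+3$. For $j=\lceil\lambda/w(f)\rceil$ we have $\fa_\lambda(u)\supset\fa_\lambda(v)+(f^j)$. The latter ideal has colength $\dim R/\fa_\lambda(v)-\dim R/\fa_{\lambda-jv(f)}(v)$. Hence
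\[
\varepsilon\leq A(u)^n\vol(u)\leq(n+3)^n\,n\vol(v)\,\frac{\ord_xf}{w(f)}.\qedhere
\]
\end{proof}

\section{Bounds on Seshadri constants and on the anticanonical volume}\label{s-sesh}

In this section $X$ is projective and $\varepsilon$-Skoda.

\subsection{Propagation of multiplicities}
Let $H$ be an ample $\Q$-divisor such that
\begin{equation}\label{e-scale}
H-K_X\text{ is nef}\qquad\text{and}\qquad s(H;y)>1\ \text{ for all }y\in X.
\end{equation}
We take degrees with respect to $H$, so every subvariety has degree at least $1$. For an integer $\sigma\geq1$ we define
\[
\Sigma(x,\sigma)=\{y\in X\mid\ord_yD\geq1\text{ for all }D\in|H|_\Q\text{ with }\ord_xD\geq\sigma\}.
\]
By considering $D/\sigma'+(1-1/\sigma')D'$, where $D'\in|H|_\Q$ avoids $y$, we see that
\begin{equation}\label{e-trans}
y\in\Sigma(x,\sigma)\quad\Longrightarrow\quad\Sigma(y,\sigma')\subset\Sigma(x,\sigma\sigma').
\end{equation}

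\begin{proposition}\label{p-prop}
Put $c_1=\lceil32n^2/\varepsilon^2\rceil$. If a subvariety $Z$ satisfies $\deg Z\leq\sigma\mult_xZ$, then $Z\subset\Sigma(x,c_1\sigma)$.
\end{proposition}

\begin{proof}
We may assume $d=\dim Z\geq1$. Let $E$ be the exceptional divisor of the blow-up of $x$ and $Z'$ the strict transform of $Z$. Then $H-E$ is ample and
\begin{equation}\label{e-neg}
(H-2\sigma E)\cdot(H-E)^{d-1}\cdot Z'=\deg Z-2\sigma\mult_xZ<0.
\end{equation}
If $Z=X$, no $D\in|H|_\Q$ has $\ord_xD\geq2\sigma$, and we are done. So assume $Z\neq X$, and fix $y\in Z$.

We first prove a non-uniform estimate. Take a normal projective model over the blow-up, with an ample divisor $B$ and a prime divisor $P$ dominating $Z'$. Choose a Cartier divisor $G$ which has coefficient $1$ along $P$ and no other positive coefficient. Put $\xi=(H-E)^{d-1}\cdot B^{n-1-d}\cdot P$.

Let $D\in|H|_\Q$ have $\ord_xD\geq2\sigma$. Omitting pull-backs, the divisor $D-2\sigma E-\ord_P(D)G$ is effective and does not contain $P$, so it is non-negative on $\xi$. By \eqref{e-neg}, $\ord_PD$ is bounded below by a positive number independent of $D$. By \eqref{e-skoda}, so is $\ord_yD$.

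Therefore every $D\in|H|_\Q$ with $v_y(D)$ small enough has $\ord_xD<2\sigma$, and so $v_x(D)\leq2n\sigma/\varepsilon$. Put $\lambda=\varepsilon/(8n\sigma)$. Corollary~\ref{c-convex}, applied to $v_y$ and $\lambda v_x$ with $\tau=1$ and $t_0=1/2$, gives $w$ with
\[
A(w)\leq3n,\qquad w(D)\geq\ord_yD+\lambda\ord_xD-\tfrac12\quad\text{for all }D\in|H|_\Q.
\]
By \eqref{e-scale}, the members of $|H|_\Q$ with $\ord_y\geq1$ have no common point except $y$. So the centre of $w$ is $y$. Proposition~\ref{p-approx} now gives
\[
\ord_yD\geq\frac{\varepsilon}{3n}\Bigl(\lambda\ord_xD-\frac12\Bigr),
\]
which is at least $1$ when $\ord_xD\geq c_1\sigma$.
\end{proof}

\begin{proposition}\label{p-cover}
There is $C=C(n,\varepsilon,\sigma)$ such that $\Sigma(x,\sigma)$ is contained in the union of at most $C$ subvarieties of degree at most $C$.
\end{proposition}

\begin{proof}
Define $\sigma_0=\sigma$, $b_i=N\sigma_i^n+1$ and $\sigma_{i+1}=2c_1b_i\sigma_i$. If $H^n\leq b_n$, take $X$ itself. Assume $H^n>b_n$.

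Fix $i\leq n$. On the blow-up of $x$, the divisor $H-\sigma_iE$ has volume at least $H^n-N\sigma_i^n>0$. For $l$ large and divisible, let $lD_1,\dots,lD_n$ be general members of $|\cO_X(lH)\otimes\fm_x^{l\sigma_i}|$. Put $\Gamma_0=X$ and write
\[
D_j\cdot\Gamma_{j-1}=\Gamma_j+\Lambda_j,
\]
where $\Lambda_j$ is the part supported in the base locus. By Theorem~\ref{t-quoted}(5), we may assume that the effective $\Q$-cycle $\Lambda^{(i)}=\sum_j\Lambda_j$ has total degree $H^n-\deg\Gamma_n\leq b_i$. Call a subvariety \emph{heavy} if it has coefficient at least $1/2$ in some $\Lambda^{(i)}$. The number and the degrees of the heavy subvarieties are at most $2\sum_i b_i$.

Let $Z\subset\Sigma(x,\sigma_i)$ be a subvariety of dimension $d$, and let $y\in Z$ be general. Since $\ord_yD_j\geq1$, we have
\[
\mult_y\Gamma_j+\mult_y\Lambda_j\geq\mult_y\Gamma_{j-1}.
\]
As $Z$ lies in the base locus, $y\notin\Gamma_{n-d}$. Hence $\mult_y\Lambda^{(i)}\geq1$. All components of $\Lambda^{(i)}$ through $y$ contain $Z$. So either $Z$ is heavy, or some component $Z'\supsetneq Z$ satisfies $\deg Z'\leq2b_i\mult_yZ'$. In the second case $Z'\subset\Sigma(x,\sigma_{i+1})$, by Proposition~\ref{p-prop} and \eqref{e-trans}. The dimension increases at each step, so every point of $\Sigma(x,\sigma)$ lies on a heavy subvariety.
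\end{proof}

\subsection{Bounding Seshadri constants}

\begin{theorem}\label{t-sesh}
There is $c=c(n,\varepsilon)>0$ such that $s(L;x)\geq c$ for every polarisation $L$ and every $x\in X$.
\end{theorem}

\begin{proof}
The number $s=\inf_xs(L;x)$ is positive, and we may assume $s\leq1$. Choose a rational $s'\in(s/2,s)$. Then $H=L/s'$ satisfies \eqref{e-scale}, and there are a point $x$ and a curve $B$ with $H\cdot B\leq2\mult_xB$. By Propositions~\ref{p-prop} and~\ref{p-cover}, $B$ lies in a subvariety $Z$ of dimension $d\geq1$ with $H^d\cdot Z\leq C(n,\varepsilon,2c_1)$. On the other hand $H^d\cdot Z\geq(s'N!^2)^{-d}$ by Corollary~\ref{c-integral}. This bounds $s'$ from below.
\end{proof}

\subsection{Bounding volumes}

The Fano condition enters through the sign $\tau=-1$ in Corollary~\ref{c-convex}. It gives a substitute for the Koll\'ar--Shokurov connectedness theorem.

\begin{theorem}\label{t-vol}
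If $-K_X$ is ample, then $(-K_X)^n$ is bounded above in terms of $n$ and $\varepsilon$.
\end{theorem}

\begin{proof}
Put $L=-K_X$. By Theorem~\ref{t-sesh}, $H=bL$ satisfies \eqref{e-scale} for an integer $b=b(n,\varepsilon)$. Fix $x\in X$. As $\mult_xX\leq N$, a dimension count shows that it suffices to bound $\ord_xD$ for $D\in|H|_\Q$.

Let $y\in X$ and $\sigma=\lceil2n+2n/\varepsilon\rceil$. For $z\in\{x,y\}$ put
\[
\beta_z(w)=\inf\{w(D)\mid D\in|L|_\Q,\ \ord_zD\geq\sigma\}.
\]
We may assume that such divisors exist, since otherwise $L^n\leq N\sigma^n$. Consider the set
\[
\mathcal W=\{w\mid A(w)\leq n,\ \ \beta_x(w)+\beta_y(w)\geq\sigma-2n+2A(w)\}.
\]
It contains $v_x$ and $v_y$. It is compact for pointwise convergence: $A$ is lower semicontinuous, the $\beta_z$ are upper semicontinuous, and $|w(f)|$ is bounded on $\{A\leq n\}$ for each $f\neq0$ by Proposition~\ref{p-approx}.

For $w\in\mathcal W$, one of $\beta_x(w),\beta_y(w)$ is at least $n/\varepsilon$. By Proposition~\ref{p-approx}, the centre of $w$ lies in $\Sigma(x,b\sigma)\cup\Sigma(y,b\sigma)$. By Proposition~\ref{p-cover}, this set is contained in a union $T$ of at most $2C$ subvarieties of degree at most $C$, where $C$ is an integer depending only on $n$ and $\varepsilon$.

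We claim that $x$ and $y$ lie in the same connected component of $T$. Otherwise write $T=T_1\sqcup T_2$ with $T_1,T_2$ closed, separating $x$ from $y$. The valuations of $\mathcal W$ centred in $T_i$ form a non-empty compact set $\mathcal W_i$. Let $w_i$ minimise $A$ on $\mathcal W_i$, and say $A(w_1)\geq A(w_2)$.

Apply Corollary~\ref{c-convex} to $L$, $\tau=-1$ and the valuations $(1-\lambda)w_1$ and $\lambda w_2$, where $\lambda>0$ is small. We get $w$ and $t=O(\lambda)$ with
\begin{align*}
A(w)&\leq(1-\lambda)A(w_1)+\lambda A(w_2)-t,\\
w(D)&\geq(1-\lambda)w_1(D)+\lambda w_2(D)-t\qquad\text{for all }D\in|L|_\Q.
\end{align*}
These inequalities imply $w\in\mathcal W$. Apply the second one to finitely many divisors cutting out $T_1$: for small $\lambda$ we get $w\in\mathcal W_1$. The minimality of $A(w_1)$ now forces $t=0$. Then $w(D)>0$ for every $D\in|L|_\Q$ containing $T_2$. So the centre of $w$ lies in $T_1\cap T_2=\emptyset$, a contradiction.

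Thus $x$ and $y$ are joined by a chain of at most $2C$ subvarieties of degree at most $C$. By Proposition~\ref{p-prop} and \eqref{e-trans}, $y\in\Sigma(x,(c_1C)^{2C})$. As $y$ is arbitrary, every $D\in|H|_\Q$ has $\ord_xD<(c_1C)^{2C}$.
\end{proof}

\section{Boundedness of polarised varieties and of Fano varieties}\label{s-bdd}

In this section we prove the main theorems. We first dominate $X$ by a bounded variety, and then show that the pull-back of $L$ is semiample on the generic fibre of the resulting family.

\subsection{A bounded model}

\begin{lemma}\label{l-model}
Let $X$ be projective and $\varepsilon$-Skoda, with a polarisation $L$ such that $L^n\leq V$. There are an integer $a=a(n,\varepsilon)$, divisors $D\in|aL|$ and $D'\in|K_X+aL|$, a birational morphism $f\colon Y\to X$ from a normal projective variety, and a finite morphism $\psi\colon Y\to\mathbb P^{N'}$, such that:
\begin{enumerate}
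\item $\psi$ is birational onto its image and is given by a subsystem of $|aL|$;
\item each fibre of $f$ is, as a set, the preimage of a linear subspace under $\psi$;
\item the exceptional locus of $f$ lies in $\Supp f^*D$;
\item $N'$ and the degrees of $Y$, $f^*D$ and $f^*D'$ are bounded in terms of $n$, $\varepsilon$ and $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{t-sesh}, we can choose $a$ such that $(a-1)L$ has Seshadri constant greater than $2(n+2)$ everywhere. The same then holds for $G=aL-K_X$. Let
\[
S=\bigcap_e\phi^eH^0(X,K_X+qG)\subset H^0(X,aL).
\]
This is a decreasing intersection, so it equals its $e$-th term for large $e$. Let $\mathcal T$ be the subsheaf generated by $S$, and let $\mathcal T_e=\phi^e(\cO_X(K_X+qG))$.

Let $x\neq x'$. The divisor $G-(n+2)(E_x+E_{x'})$ is ample on the blow-up of the two points. Up to twists by Cartier multiples of $G$, there are finitely many sheaves $\cO_X(K_X+qG)$. So Serre vanishing shows that, for large $q$, the global sections of $\cO_X(K_X+qG)$ surject onto its quotient by $(\fm_x\fm_{x'})^{(n+1)q}$.

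For large $q$ we have $\fm_x^{(n+1)q}\subset\fm_x^{[q]}$ by Theorem~\ref{t-rees}(1), and likewise at $x'$. Hence $S$ surjects onto $\mathcal T_e/\fm_x\mathcal T_e\oplus\mathcal T_e/\fm_{x'}\mathcal T_e$. By Nakayama's lemma, $\mathcal T_e=\mathcal T$ at both points. So the linear subspaces $\mathbb P(\mathcal T/\fm_x\mathcal T)\subset\mathbb P(S)$ are pairwise disjoint. At a smooth point $\fm_x^{(n+1)q}\subset(\fm_x^2)^{[q]}$, so $S$ also separates tangent vectors there.

Let $Y$ be the normalised blow-up of $\mathcal T$ and $\psi\colon Y\to\mathbb P(S)$ the induced morphism. It maps $f^{-1}(x)$ finitely into $\mathbb P(\mathcal T/\fm_x\mathcal T)$. So $\psi$ is finite, and (1) and (2) hold.

Let $D$ be the divisor of an element of $S$. Then $f^*D=M+E$ with $M\in|\psi^*\cO(1)|$ and $E\geq0$. As $-E$ is $f$-ample, (3) holds. The same construction with $G=aL$ provides $D'$. Finally,
\[
M^n\leq af^*L\cdot M^{n-1}\leq a^nV,\qquad f^*D'\cdot M^{n-1}\leq(a+1)f^*L\cdot M^{n-1},
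\]
and $\dim S\leq M^n+n$.
\end{proof}

\subsection{A criterion for semiampleness}

\begin{lemma}\label{l-semi}
Let $W$ be a reduced projective $k$-scheme, $L$ a nef line bundle, and $\mathcal R\subset W\times W$ a closed set-theoretic equivalence relation. Assume that
\begin{enumerate}
\item $L$ is torsion on the equivalence class of every geometric point, and
\item $L$ is big on every subvariety $V$ such that $\mathcal R\cap(V\times V)\to V$ is generically finite.
\end{enumerate}
Then $L$ is semiample.
\end{lemma}

\begin{proof}
The hypotheses pass to closed subsets, and we use induction on $\dim W$. Let $S\subset W$ be the union of the components on which $\mathcal R$ is generically finite and of a hyperplane section of each other component. By semicontinuity of fibre dimension, $S$ meets every class. By (2), Theorem~\ref{t-quoted}(1) and induction, $L|_S$ is semiample. Let $S\to\bar S$ be the associated contraction.

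By (2), a curve of $L$-degree zero lies in one class, hence so does each fibre of $S\to\bar S$. By (1), the intersection of a class with $S$ has finite image in $\bar S$. So $\mathcal R$ induces a finite equivalence relation on $\bar S$. Let $Z$ be its quotient, given by Theorem~\ref{t-quoted}(2).

Let $\Gamma\subset W\times Z$ be the image of $\mathcal R\cap(W\times S)$. Then $\Gamma\to W$ is a finite universal homeomorphism, and the fibres of $\Gamma\to Z$ are the classes. By (1) and Theorem~\ref{t-quoted}(3), a power of $L|_\Gamma$ is the pull-back of a line bundle under a surjection $\Gamma\to Z'$ with $Z'$ finite over $Z$. This line bundle is ample by (2) and the Nakai--Moishezon criterion. We conclude by Theorem~\ref{t-quoted}(1).
\end{proof}

\subsection{Proofs of the main theorems}

We use the following form of Noetherian induction. Suppose a sequence of objects is bounded over $\Z$. After passing to a subsequence, they are the fibres at geometric points $t_i$ of a family over an integral scheme $T$ of finite type over $\Z$, and every proper closed subset of $T$ contains only finitely many $t_i$. A construction on the geometric generic fibre spreads out after replacing $T$ by a finite cover of a dense open subset. We do so without further comment. A constructible subset of $T$ which avoids all the $t_i$ avoids the generic point.

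\begin{proof}[Proof of Theorem~\ref{t-pol}]
By Proposition~\ref{p-equiv} we may assume that $X$ is $\varepsilon$-Skoda. Part (1) is then Theorem~\ref{t-sesh}.

For (2), let $(X_i,L_i)$ be a sequence as in the statement, over fields of possibly different characteristics. It suffices to find $m$ such that $mL_i$ is Cartier and very ample along a subsequence. Apply Lemma~\ref{l-model} and put $r=N!$. The $Y_i$ are normalisations of varieties of bounded degree. By Corollary~\ref{c-integral}, $rf_i^*D_i$ and $rf_i^*D_i'$ are effective Weil divisors of bounded degree. So we may assume that these data are fibres of a family over $T$ as above. Let $Y$ be its geometric generic fibre, which is normal.

If $Y$ has positive characteristic, let $W\to Y$ be given by Theorem~\ref{t-quoted}(4). If it has characteristic $0$, let $W\to Y$ be a log resolution of $Y$ and the two divisors. Spreading out gives morphisms $g_i\colon W_i\to X_i$ with $W_i$ normal and with connected fibres.

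Choose an effective Cartier divisor on $Y$ which dominates the two divisors. Its pull-back to $W_i$ dominates the effective integral divisors $rg_i^*D_i$ and $rg_i^*D_i'$. Hence their coefficients are constant along a subsequence. As $W$ is $\Q$-factorial, we obtain $\Q$-Cartier divisors $L$ and $K$ on $W$ which specialise to the classes of $g_i^*L_i$ and $g_i^*K_{X_i}$. By specialisation, $L$ is nef and big and $L-K$ is nef. We claim that $L$ is semiample.

\emph{Positive characteristic.} Here all the $X_i$ have the same characteristic $p$. In the family, declare two points related if they lie in the preimage of a linear subspace of $\mathbb P^{N'}$, and this preimage is connected with $L$ numerically trivial on it. This defines a constructible subset $\mathcal R$ of the fibre product. By Lemma~\ref{l-model}(2), its fibre at $t_i$ is $W_i\times_{X_i}W_i$. So, after shrinking $T$, it is a closed equivalence relation. Condition (2) of Lemma~\ref{l-semi} holds on $W$ by specialisation, since the $L_i$ are ample.

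Let $\ell>N$ be a prime different from $p$. Let $x\in X_i$, with henselian local ring $R^h$. Let $U\subset\Spec R^h$ be the open set of regular points over which $g_i$ is finite. Its complement has codimension at least two, and $g_i$ is a universal homeomorphism over $U$. Proper base change, the normality of $W_i$ and Kummer theory give
\[
H^1(g_i^{-1}(x),\mu_\ell)=H^1(W_i\times_{X_i}\Spec R^h,\mu_\ell)\hookrightarrow H^1(U,\mu_\ell)=\mathrm{Cl}(R^h)[\ell].
\]
The last group vanishes by Theorem~\ref{t-local}(3).

By constructibility, the class $B$ of every geometric point of $W$ is connected, has $H^1(B,\mu_\ell)=0$, and $L|_B$ is numerically trivial. The group $(\mathrm{Pic}^0B)_{\mathrm{red}}$ has no $\ell$-torsion. So it is unipotent, and therefore killed by a power of $p$. A multiple of $L|_B$ lies in it, so $L|_B$ is torsion. Lemma~\ref{l-semi} shows that $L$ is semiample.

\emph{Characteristic $0$.} By Lemma~\ref{l-model}(3), along a subsequence the reduced $g_i$-exceptional divisor is the specialisation of a fixed simple normal crossing divisor $E$. Put $J=K_W+(1-1/r)E-K$. The log discrepancies of $X_i$ are positive multiples of $1/r$ by Corollary~\ref{c-integral}. So a fixed multiple of $J$ specialises to the class of an effective $g_i$-exceptional divisor.

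By semicontinuity, this multiple of $J$ has a section on $W$, and $h^0(j(2L+J))=h^0(2jL)$ for divisible $j$. Now
\[
2L+J=K_W+(1-1/r)E+(2L-K),
\]
and $2L-K$ is nef and big. By finite generation of klt log canonical rings in characteristic $0$ \cite{BCHM10}, the section ring of $2L+J$ is finitely generated, and hence so is that of $L$. As $L$ is nef and big, it is semiample \cite[Theorem 2.3.15]{Laz04}.

In both cases, take sections generating a multiple of $L$. In positive characteristic, raise them to a $p$-power so that they lie in the function field of $Y$. Spreading them out, we find a fixed $m$ such that every point of $X_i$ is avoided by a member of $|mL_i|$. So $mL_i$ is Cartier and free. If we take $m$ divisible by $a$, then $|mL_i|$ defines a finite birational morphism onto a variety of degree at most $m^nV$. The normalisations of these varieties form a bounded polarised family. Hence a fixed multiple of $L_i$ is very ample.
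\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
In positive characteristic, Proposition~\ref{p-equiv} and Theorem~\ref{t-vol} bound $(-K_X)^n$ in terms of $n$ and $\varepsilon$. By Theorem~\ref{t-pol}(2), a fixed multiple of $-K_X$ embeds $X$ with bounded degree.

In characteristic $0$, the local index of $K_X$ is at most $n^n/\varepsilon$ by \cite[Corollary 1.4]{XZ21}. So log discrepancies are bounded away from zero, and \cite[Theorem 1.1]{Bir21} applies.
\end{proof}

\begin{corollary}\label{c-irr}
The numbers $h^j(X,\cO_X)$ are bounded on $\mathcal X_{n,\varepsilon}$. For $j>0$ they vanish if the characteristic exceeds a constant depending only on $n$ and $\varepsilon$.
\end{corollary}

\begin{proof}
The first claim follows from boundedness. If the second fails, take a sequence of counterexamples whose characteristics tend to infinity, embedded by a fixed multiple of $-K_X$. The geometric generic fibre of the resulting family is a normal Fano variety in characteristic $0$. Spreading out a log resolution shows that it is klt. Kawamata--Viehweg vanishing and semicontinuity give a contradiction.
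\end{proof}

\begin{remark}
To deduce the BAB conjecture over algebraically closed fields from Theorem~\ref{t-main}, one has to show that $\varepsilon$-klt Fano varieties are $\varepsilon'$-Skoda for some $\varepsilon'=\varepsilon'(n,\varepsilon)$. This cannot be done by a purely local argument: the surface singularities $A_j$ are canonical, and their local volumes tend to zero. We leave it open.
\end{remark}

\begin{thebibliography}{BCHM10}
\bibitem[Ale94]{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).
\bibitem[BM23]{BM23} F.~Bernasconi, G.~Martin, \emph{Bounding geometrically integral del Pezzo surfaces}, arXiv preprint (2023).
\bibitem[BD26]{BD26} S.~Bhutani, S.~Das, \emph{Boundedness of geometrically integral $\epsilon$-klt del Pezzo surfaces}, arXiv:2609.24968.
\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).
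\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BGR84]{BGR84} S.~Bosch, U.~G\"untzer, R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[Cam91]{Cam91} F.~Campana, \emph{Une version g\'eom\'etrique g\'en\'eralis\'ee du th\'eor\`eme du produit de Nadel}, Bull. Soc. Math. France 119 (1991).
\bibitem[Can20]{Can20} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, Pure Appl. Math. Q. 16 (2020).
\bibitem[CT20]{CT20} P.~Cascini, H.~Tanaka, \emph{Relative semi-ampleness in positive characteristic}, Proc. Lond. Math. Soc. 121 (2020).
\bibitem[Cut13]{Cut13} S.~D.~Cutkosky, \emph{Multiplicities associated to graded families of ideals}, Algebra Number Theory 7 (2013).
\bibitem[dJ96]{dJ96} A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
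\bibitem[Dem93]{Dem93} J.-P.~Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).
\bibitem[ELS03]{ELS03} L.~Ein, R.~Lazarsfeld, K.~Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. 125 (2003).
\bibitem[Ful98]{Ful98} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Jia26]{Jia26} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.
\bibitem[Kee99]{Kee99} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).
\bibitem[Kle71]{Kle71} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII.
\bibitem[Kol12]{Kol12} J.~Koll\'ar, \emph{Quotients by finite equivalence relations}, MSRI Publ. 59 (2012).
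\bibitem[KMM92]{KMM92} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).
\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).
\bibitem[MS14]{MS14} M.~Musta\c t\u a, K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).
\bibitem[Nad91]{Nad91} A.~Nadel, \emph{The boundedness of degree of Fano varieties with Picard number one}, J. Amer. Math. Soc. 4 (1991).
\bibitem[Ree61]{Ree61} D.~Rees, \emph{A note on analytically unramified local rings}, J. London Math. Soc. 36 (1961).
\bibitem[Ree89]{Ree89} D.~Rees, \emph{Izumi's theorem}, Commutative algebra, MSRI Publ. 15 (1989).
\bibitem[Sat24]{Sat24} K.~Sato, \emph{Boundedness of weak Fano threefolds with fixed Gorenstein index in positive characteristic}, arXiv:2403.02596.
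\bibitem[Tak07]{Tak07} S.~Takagi, \emph{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. 47 (2007).
\bibitem[WW26]{WW26} J.~Waldron, J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.
\bibitem[XZ21]{XZ21} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).
\end{thebibliography}

\end{document}
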